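# Hierarchical Oracles for Spectral Sparsifiers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study local access to spectral sparsifiers of simple unweighted graphs with $n$ vertices and $m$ edges. For sparsifiers with $\tilde O(n/\varepsilon^2)$ edges we obtain: (i) query time $\tilde O(Q)$ after preprocessing time $\tilde O(m/Q)$, for every $m/n\le Q\le\sqrt m$; (ii) query time $\tilde O(\sqrt m)$ with *no* preprocessing; (iii) polylogarithmic query time after preprocessing time $\tilde O(n)$. For constant $\varepsilon$, this trade-off is optimal in the adjacency-list model, up to polylogarithmic factors.

## 1 Introduction

Computations on large networks often begin by replacing the network with a *sparsifier*, a reweighted subgraph with few edges that approximates all cuts [2] or, more strongly, the Laplacian quadratic form [20, 21]. Writing down a sparsifier requires reading essentially the whole input, since an unread edge may be a bridge. Deciding whether one *given* edge belongs to it may be much cheaper. The difficulty is that the answers for all edges must together describe a single valid sparsifier.

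***Problem Setting and Related Work.*** Two models of such access have been studied. A *local computation algorithm* (LCA) [19] has no preprocessing, and answers each query by probing the graph and reading a shared random tape. An *adjacency oracle* [4] preprocesses the graph in sublinear time and then answers queries in polylogarithmic time.

Work in these models has concentrated on connectivity and distances. Levi, Ron and Rubinfeld [14] introduced LCAs for sparse connected subgraphs and proved an $\Omega(\sqrt n)$ lower bound. Lenzen and Levi [13] achieved $\tilde O(n^{2/3})$ probes for bounded degree. For spanners with $\tilde O(n)$ edges in graphs of maximum degree $\Delta$, Parter et al. [17] achieved $\tilde O(n^{2/3}\Delta^4)$ probes, which Arviv et al. [1] improved to $\tilde O(n^{2/3}\Delta^2)$. The lower bound of [17] for general densities is $\Omega(\min\{\sqrt n,n^2/m\})$. See also [7] for connected subgraphs obtained by edge sampling, and [18] for expanders.

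The closest work is that of Bodwin and Fleischmann [4]. In time $\tilde O(n)$ they build adjacency oracles for sparse connected subgraphs, and for $k$-connectivity certificates with polylogarithmic $k$. This also gives LCAs with $\tilde O(n)$ probes. They propose interpolating between the two models, and leave the resulting trade-off between preprocessing and query time open.

None of these subgraphs approximates cut values. Lee [12] approximates cuts in sublinear time, but with an additive error. To our knowledge, no sublinear LCA or adjacency oracle was known for near-linear-size cut or spectral sparsifiers with purely multiplicative error. We address two questions: (i) can such sparsifiers be accessed locally at all, and (ii) what is the optimal trade-off between preprocessing and query time?

***Our Contributions.*** We answer both questions, up to polylogarithmic factors, by providing:

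*(i)* A structural theorem (Section 3). For all but $\tilde O(n)$ edges of any graph, random walks from the two endpoints can be coupled before their future distributions have changed much.

*(ii)* The SKEL oracle (Section 4), an adjacency oracle for a spectral sparsifier, built in time $\tilde O(n)$.

*(iii)* The HOSS oracle (Section 5), our main result, with preprocessing time $\tilde O(m/Q)$ and query time $\tilde O(Q)$. It yields an LCA with $\tilde O(\sqrt m)$ probes.

*(iv)* A matching lower bound (Section 6), which holds even if only connectivity must be preserved.

| | preserves | preprocessing $P$ | query time |
|---|---|---|---|
| [1] | distances (polylogarithmic stretch) | none | $n^{2/3}\Delta^2$ |
| [4] | connectivity | none | $n$ |
| [4] | connectivity | $n$ | $1$ |
| SKEL | Laplacian form | $n$ | $1$ |
| HOSS | Laplacian form | $\sqrt m\le P\le n$ | $m/P$ |
| HOSS as an LCA | Laplacian form | none | $\sqrt m$ |
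| lower bound | connectivity | $P\ll n$ | $\min\{\sqrt m,\ m/P\}$ |

**Table 1.** Local access to subgraphs with $\tilde O(n)$ edges. Polylogarithmic factors are omitted, and the lower bound assumes $m\gg n$.

HOSS transfers the main idea of the HORN oracle of Kontogiannis, Wagner and Zaroliagis [11] from time-dependent shortest paths to electrical networks. HORN uses a hierarchy of random landmarks, in which frequent landmarks cover few vertices and rare ones cover many. A short search from the query vertex meets an informed landmark at the level appropriate to the query. (Sampled hierarchies also underlie [22].) We replace Dijkstra balls by random walks, and show that two endpoints which often report the same landmark have small effective resistance. Where [11] assumes that travel times have bounded slopes, we prove a corresponding property of walk distributions.

Several other ingredients have known origins. The entropy method behind Section 3 is used in [3]. Walks that meet each other, or meet a precomputed set, appear in [9, 15], and with a similar trade-off for clusterable graphs in [8]. Comparing objects through shared random samples goes back to [5]. The sample used by SKEL follows [10, 12], and the lower bound develops the hidden-cut argument of [14, 17].

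Our sparsifiers have a polylogarithmic overhead in size, so we make no claim about subgraphs with $(1+\varepsilon)n$ edges.

## 2 Preliminaries

***Notation and Terminology.*** The input is a simple unweighted undirected graph $G=(V,E)$ with $V=[n]$, together with a bound $m\ge|E|$, where $n\le m\le n^2$. A *probe* returns the degree $d_x$ of a vertex $x$, or a specified entry of its adjacency list. We write $d$ for the vector of degrees, $L$ for the Laplacian, and $\mathcal E(f)=f^{\mathsf T}Lf$. A weighted subgraph $H$ is an *$\varepsilon$-sparsifier*, for $0<\varepsilon<1$, if $(1-\varepsilon)L\preceq L_H\preceq(1+\varepsilon)L$.

A *$(P,Q)$-oracle* preprocesses $G$ in time $P$. Given an edge of $G$, it returns in time $Q$ the weight of that edge in $H$, which is zero if the edge is absent. Both phases may probe $G$ and have random access to a read-only random tape. Queries do not change the stored data, so $G$ and the tape determine $H$. An LCA is a $(0,Q)$-oracle.

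"With high probability" (w.h.p.) means with probability $1-n^{-c}$, for any fixed $c$. We write $\mathrm{TV}$ for total variation distance, $\mathrm{KL}$ for relative entropy in nats, and $\nu(A)=\sum_{x\in A}\nu(x)$. Cauchy–Schwarz gives, for measures of mass at most one,
$$\|\mu-\mu'\|_1\le 2\,\|\sqrt\mu-\sqrt{\mu'}\|_2. \tag{1}$$

***Effective resistances.*** For $u\notin A$, let $\operatorname{cap}(u,A)=\min\{\mathcal E(f):f(u)=0,\ f|_A=1\}$. This equals $d_u$ times the probability that a random walk from $u$ reaches $A$ before returning to $u$ [16, Ch. 2]. The effective resistance is $R(u,v)=1/\operatorname{cap}(u,\{v\})$, and it is at most $1$ on edges of $G$. For an edge $uv$, set $r_{uv}=1/d_u+1/d_v$. Then $\sum_{e\in E}r_e\le n$. We use three known results.

**Fact A** ([20]; see [6] for this form). *Suppose that $\tilde R_e\ge R(e)$ for all edges. Keep each edge independently with probability $q_e=\min\{1,c\,\varepsilon^{-2}\tilde R_e\ln n\}$ and give it weight $1/q_e$, where $c$ is a large constant. The result is an $\varepsilon$-sparsifier w.h.p.*

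**Fact B** ([20]). *A graph with $n$ vertices, $m'$ edges and polynomially bounded weight ratio can be preprocessed in time $\tilde O(n+m')$ so that, w.h.p., all effective resistances can be estimated within a factor $2$ in polylogarithmic time each.*

**Fact C** ([23]). *If independent positive semidefinite $n\times n$ matrices have norm at most $\eta$ and their expectations sum to $I$, then their sum is $\succeq I/2$ with probability at least $1-ne^{-1/(8\eta)}$.*

By Fact A, it suffices to compute overestimates $\tilde R_e$ with sum $\tilde O(n)$. Each edge then reads its sampling coin from its own position on the tape.

***Killed walks.*** For $\kappa:V\to[1,\infty)$, consider the walk that at $x$ is killed with probability $\kappa(x)/(d_x+\kappa(x))$, and otherwise moves to a random neighbor. Its Green function $g_\kappa=(L+\operatorname{diag}\kappa)^{-1}$ is symmetric, positive within components and zero between them. It has the following standard properties.

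- A walk from $x$ visits $y$ an expected $(d_y+\kappa(y))\,g_\kappa(x,y)$ times. Hence it visits $y$ with probability $g_\kappa(x,y)/g_\kappa(y,y)$.
- $g_\kappa\kappa=\mathbf 1$, because $L\mathbf 1=0$.
- $g_\kappa$ decreases entrywise as $\kappa$ increases, by the resolvent identity
$$g_\kappa-g_{\kappa'}=g_\kappa\operatorname{diag}(\kappa'-\kappa)\,g_{\kappa'}=g_{\kappa'}\operatorname{diag}(\kappa'-\kappa)\,g_\kappa. \tag{2}$$

Capacities and killed walks extend to weighted graphs, with weighted degrees and moves proportional to the weights.

The *plain walk* has $\kappa=\mathbf 1$. We write $g=(I+L)^{-1}$, and $p_x=g(x,\cdot)$ for the distribution of its last vertex. All rows and columns of $g$ sum to one.

For $t\ge1$, the *$t$-walk* has $\kappa=\mathbf 1+d/t$. When it is killed at $y$, it *halts at $y$* with probability $(d_y/t)/(1+d_y/t)$, and is otherwise lost. Its halting law is the sub-probability measure
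$$\rho^t_x(y)=g_{\mathbf 1+d/t}(x,y)\,d_y/t .$$
A $t$-walk makes $t\rho_x^t(V)\le t$ moves in expectation, and can be coupled to be a prefix of a plain walk.

The next lemma uses the simplicity of $G$. Lemmas 1–4 are proved in Appendix A.

**Lemma 1.** *Let $\kappa=\mathbf 1$ or $\kappa=\mathbf 1+d/t$, and let $d_y\ge1$. Then $d_y/2\le 1/g_\kappa(y,y)\le3d_y$. Hence the walk from $x$ visits $y$ with probability between $\frac12d_y\,g_\kappa(x,y)$ and $3d_y\,g_\kappa(x,y)$.*

A large resistance between two vertices keeps their walks apart.

**Lemma 2.** *Let $u\neq v$ lie in one component of a weighted graph. There is a set $A$ such that the plain walk from $u$ visits $A$ with probability at most $4g(u,u)/R(u,v)$, and the plain walk from $v$ visits $V\setminus A$ with probability at most $4g(v,v)/R(u,v)$.*

## 3 The slopes of walk distributions

We now show that walk distributions change slowly across most edges. The first bound concerns a single destination.

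**Lemma 3.** *In any weighted graph, for every $\kappa\ge\mathbf 1$ and every vertex $y$, we have $\mathcal E\big(\sqrt{g_\kappa(\cdot,y)}\big)\le\frac14\ln\kappa(V)$.*

The second concerns whole distributions. Define the *slope* at $x$ as $\sigma(x)=\sum_{y\sim x}\mathrm{KL}(p_y\|p_x)$.

**Lemma 4.** *(i) $\sigma(V)\le n\ln n$. (ii) For every $u$, the function $\Phi(y)=\mathrm{KL}(p_y\|p_u)$ satisfies $(I+L)\Phi\ge-\sigma$ on the component of $u$.*

Set
$$J=\max\{1,\lceil\log_2(m/n)\rceil\},\qquad T=\{2,4,\dots,2^J\},\qquad \beta=\frac1{20J}.$$
Call an edge $uv$, with $u<v$, *smooth* if there are $t\in T$ and a measure $\nu$ on $V$ such that:

- **(S1)** $\nu\le\rho_u^t$, $\ \nu\le\rho_v^t$, and $\nu(V)\ge2\beta$;
- **(S2)** every $y$ in the support of $\nu$ has $d_y\ge\beta t$ and $\mathrm{TV}(p_y,p_u)\le1/4$.

Thus the two $t$-walks can be coupled to halt, with probability at least $2\beta$, at a common vertex whose degree is large enough to pay for the walk, and whose distribution $p_y$ still resembles $p_u$.

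**Theorem 5.** *All but $O(n\log^4n)$ edges of $G$ are smooth.*

*Proof of Theorem 5.* For the analysis only, we kill walks faster where the slope is large. Let
$$\kappa=\mathbf 1+(8/\beta)\,\sigma+d/2^J .$$
By Lemma 4(i), $\kappa(V)=O(n\log^2n)$. For $t\in T\cup\{1\}$, put $h_t=g_{\kappa+d/t}$ and $a_t=h_t\kappa$. Then $h_t(d/t)=\mathbf 1-a_t$, so $0\le a_t\le1$. By symmetry of $h_t$,
$$\sum_y\frac{d_y}{t}\,a_t(y)=\langle\mathbf 1-a_t,\kappa\rangle\le\kappa(V). \tag{3}$$
Since $\kappa\ge d/2^J$, we also have $a_{2^J}\ge1/2$.

Define a measure on $T\times V$ by
$$\mu_u(t,y)=h_t(u,y)\,\frac{d_y}{t}\,a_{t/2}(y).$$
By (2), $\sum_y\mu_u(t,y)=a_t(u)-a_{t/2}(u)$. The mass of $\mu_u$ therefore telescopes to $a_{2^J}(u)-a_1(u)$. It lies in $[1/4,1]$ unless $a_1(u)>1/4$. By (3) with $t=1$, at most $4\kappa(V)$ edges have such an endpoint. Discard these edges.

By Lemma 3 and (3),
$$\sum_{uv\in E}\|\sqrt{\mu_u}-\sqrt{\mu_v}\|_2^2=\sum_{t\in T}\sum_y\frac{d_y}{t}\,a_{t/2}(y)\,\mathcal E\big(\sqrt{h_t(\cdot,y)}\big)\le J\,\kappa(V)\ln(\kappa(V)+m).$$
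The right side is $O(n\log^4n)$. Discard also the $O(n\log^4n)$ edges with $\|\sqrt{\mu_u}-\sqrt{\mu_v}\|_2>1/40$.

Let $uv$ be a remaining edge. By (1), $\min\{\mu_u,\mu_v\}$ has mass at least $1/4-1/20=1/5$. Hence, for some $t\in T$, the measure $\nu_0=\min\{\mu_u(t,\cdot),\mu_v(t,\cdot)\}$ has mass at least $1/(5J)=4\beta$. Since $h_t\le g_{\mathbf 1+d/t}$, it is dominated by both $\rho_u^t$ and $\rho_v^t$.

It remains to remove the vertices that violate (S2). Those with $d_y<\beta t$ have $\nu_0$-mass at most $\beta\sum_yh_t(u,y)\le\beta$. Next, Lemma 4(ii) and $\Phi\ge0$ give
$$0=\Phi(u)=\Big(h_t\big(L+\operatorname{diag}(\kappa+d/t)\big)\Phi\Big)(u)\ \ge\ -(h_t\sigma)(u)+\sum_yh_t(u,y)\frac{d_y}{t}\,\Phi(y).$$
As $h_t\sigma\le(\beta/8)\,h_t\kappa\le\beta/8$, we get $\sum_y\nu_0(y)\Phi(y)\le\beta/8$. So the vertices with $\Phi(y)>1/8$ have $\nu_0$-mass at most $\beta$. All others satisfy $\mathrm{TV}(p_y,p_u)\le1/4$ by Pinsker's inequality. Removing both sets from $\nu_0$ leaves the required $\nu$. ∎

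## 4 An oracle with fully-informed vertices

We first treat the case in which preprocessing can afford to visit every vertex.

***The SKEL oracle.*** A *skeleton* $G'$ is built as follows. Every non-isolated vertex $x$ draws $b=\Theta(\log n)$ independent uniform neighbors, and each draw of $y$ adds weight $1/(b\,r_{xy})$ to the edge $xy$. Every edge has expected weight one. Primes denote quantities of $G'$.

SKEL builds $\Theta(\log n)$ independent skeletons and applies Fact B to each. On query $e$, it takes the largest of the resulting resistance estimates, multiplies it by $20$, and truncates the result at $1$. This is $\tilde R_e$. Resistances between different components of a skeleton are infinite.

**Theorem 6.** *SKEL is an $(\tilde O(n),\tilde O(1))$-oracle. W.h.p. it represents an $\varepsilon$-sparsifier with $O(\varepsilon^{-2}n\log^3n)$ edges.*

*Proof of Theorem 6.* The time bounds follow from Fact B.

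Fix an edge $uv$, and let $f$ attain $\operatorname{cap}(u,\{v\})$ in $G$. Then $1/R'(u,v)\le\mathcal E'(f)$, and $\mathcal E'(f)$ has expectation $1/R(u,v)$. By Markov's inequality, $R'(u,v)\ge R(u,v)/10$ with probability at least $9/10$. Thus w.h.p. every edge has such a skeleton, and all the $\tilde R_e$ are overestimates.

To bound their sum, consider one skeleton. Multiply the Laplacian of each draw by $g^{1/2}$ on both sides. By Lemma 1, the resulting matrix has norm at most $(g(x,x)+g(y,y))/(b\,r_{xy})\le2/b$. Together with $b$ copies of the fixed matrix $g/b$, these matrices have expectations summing to $I$. By Fact C, w.h.p.
$$I+L\preceq2(I+L').$$
In particular, $g'(x,x)\le2g(x,x)\le4/d_x$.

Put $\varphi_y=\sqrt{g'(\cdot,y)}$, so that $\|\varphi_y\|_2=1$. Lemma 3, applied to $G'$, gives
$$\sum_{uv\in E}\big\|\sqrt{p'_u}-\sqrt{p'_v}\big\|_2^2=\sum_y\mathcal E(\varphi_y)\le2\sum_y\big(1+\mathcal E'(\varphi_y)\big)=O(n\log n).$$
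By (1), all but $O(n\log n)$ edges of $G$ have $\mathrm{TV}(p'_u,p'_v)\le1/2$. The ends of such an edge lie in one component of $G'$, and Lemma 2 provides a set $A$ with
$$\tfrac12\le p'_u(A)+p'_v(V\setminus A)\le16\,r_{uv}/R'(u,v).$$
Hence $\sum_{e\in E}\min\{1,R'(e)\}=O(n\log n)$. Summing over the skeletons gives $\sum_e\tilde R_e=O(n\log^2n)$. Fact A and a Chernoff bound complete the proof. ∎

## 5 The HOSS oracle

We now describe the *Hierarchical Oracle for Spectral Sparsifiers* (HOSS), whose preprocessing may leave almost all vertices unvisited. Each vertex computes on demand a small set of landmarks, called its *label*. Two properties make labels useful. First, a label is distributed roughly like a sample from a walk, so the ends of a high-resistance edge seldom share a landmark. Second, the ends of a smooth edge do share a landmark, with noticeable probability, at some level of the hierarchy.

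***Description of HOSS.*** Let $m/n\le Q\le\sqrt m$. Increasing $Q$ by a factor of at most two, assume that it is a power of two and that $Q\ge2^J$. For each $t\in T$ there is

- a *near level* $(t,s)$ for every power of two $s\in[t,Q]$;
- a *far level* $(t,s)$ for every power of two $s\in[Q,\,2^{14}Jn]$.

At either kind of level, each vertex is independently a landmark with probability $1/s$. Different levels use independent randomness, as do the walks started from different vertices or in different phases. Isolated vertices are ignored.

*Preprocessing of HOSS.* A near landmark covers only itself. Its status is read from the tape, so nothing is stored.

Each far landmark $w$ runs $s/Q$ plain walks. Each walk *marks* each distinct vertex $y$ that it visits, independently with probability $\min\{1,t/d_y\}$. The *coverage* $C[w]$ is the set of vertices marked by these walks. A dictionary stores, for each covered vertex, the landmarks that cover it.

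*Computing a label.* At a near level, run $s/t$ independent $t$-walks from $u$. The label $S(u)$ is the set of landmarks they visit. At a far level, run $Q/t$ independent $t$-walks from $u$. The label $S(u)$ is the set of landmarks $w$ such that one of these walks halts in $C[w]$.

*Answering a query.* Let $\gamma=c_0/\log^6n$, for a small constant $c_0>0$. HOSS keeps $M=\Theta(\gamma^{-1}\log n)$ independent copies of every level. A copy is abandoned if its preprocessing exceeds $\Theta(m/(\gamma Q))$ operations, and a label computation is abandoned if it exceeds $\Theta(Q/\gamma)$ operations. In both cases the affected labels are empty.

The edge $uv$ is *certified* if, at some level, $S(u)\cap S(v)\ne\emptyset$ in at least $\gamma M/2$ copies. We set
$$\tilde R_{uv}=\begin{cases}96\,r_{uv}/\gamma&\text{if $uv$ is certified,}\\ 1&\text{otherwise,}\end{cases}$$
and sample the edge as in Fact A. The analysis is in Appendix B.

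**Theorem 7.** *For every $m/n\le Q\le\sqrt m$, HOSS is an $(\tilde O(m/Q),\tilde O(Q))$-oracle. W.h.p. it represents an $\varepsilon$-sparsifier with $O(\varepsilon^{-2}n\log^7n)$ edges. The time bounds hold in the worst case and do not depend on $\varepsilon$.*

The following corollaries are obtained by choosing the parameters.

**Corollary 8.** *There is an LCA with query time $\tilde O(\sqrt m)$ that w.h.p. represents an $\varepsilon$-sparsifier with $\tilde O(n/\varepsilon^2)$ edges.*

*Proof.* Take $Q=\sqrt m$ and repeat the preprocessing, from the same tape, in every query. ∎

**Corollary 9.** *For every integer $k\ge1$, the time bounds of Theorems 6 and 7 and Corollary 8 also hold for a $k$-connectivity certificate with $\tilde O(kn)$ edges. That is, w.h.p. at least $\min\{k,z\}$ edges are kept from every cut of size $z$.*

*Proof.* Take $\varepsilon=1/(2\sqrt k)$. Every edge in a cut of size $z$ has resistance at least $1/z$, so $q_e\ge\min\{1,2k/z\}$. If $z\le2k$, the whole cut is kept. Otherwise its kept edges have weight at most $z/(2k)$ each, and at least $z/2$ in total. ∎

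## 6 Optimality of the trade-off

The following bound counts only probes. It applies to sparsifiers, since they preserve connected components.

**Theorem 10.** *There is a constant $c>0$ with the following property. Let $D\ge1$ be an integer, and let $Dn/c\le m\le n^2$. Suppose that, on every graph with $n$ vertices and at most $m$ edges, a $(P,Q)$-oracle represents with probability at least $0.9$ a subgraph with the same components and at most $Dn$ edges. Then*
$$P\ge cn/D\qquad\text{or}\qquad Q(P+Q)\ge cm/D^2 .$$

The proof is in Appendix C. Take $\varepsilon$ constant, $D=\Theta(\log^7n)$ and $m\ge Dn/c$. Together with Theorem 7 and Corollary 8, it shows that the optimal query time is
$$\tilde\Theta\big(\min\{\sqrt m,\ m/P\}\big)\qquad\text{for all }P<cn/D .$$
By Theorem 6, the query time then falls from about $m/n$ to polylogarithmic while $P$ grows by only a polylogarithmic factor.

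## A Killed walks and their slopes

*Proof of Lemma 1.* Since $L+\operatorname{diag}\kappa$ is positive definite,
$$1/g_\kappa(y,y)=\min\Big\{\mathcal E(f)+\sum_x\kappa(x)f(x)^2:\ f(y)=1\Big\}.$$
The indicator of $y$ gives the upper bound $d_y+\kappa(y)\le3d_y$. Conversely, each of the $d_y$ distinct neighbors $z$ contributes at least $(1-f(z))^2+f(z)^2\ge1/2$. ∎

*Proof of Lemma 2.* Let $f:V\to[0,1]$ satisfy $f(u)=0$, $f(v)=1$ and $\mathcal E(f)=1/R(u,v)$. Put $A=\{f\ge1/2\}$. The test functions $\min\{1,2f\}$ and $\min\{1,2(1-f)\}$ show that $\operatorname{cap}(u,A)$ and $\operatorname{cap}(v,V\setminus A)$ are at most $4/R(u,v)$.

The plain walk from $u$ visits $u$ an expected $(d_u+1)\,g(u,u)$ times. After each visit, it reaches $A$ before returning with probability at most $\operatorname{cap}(u,A)/(d_u+1)$. Multiplying gives the first bound, and the second is symmetric. ∎

*Proof of Lemma 3.* Work in the component of $y$, where $h=g_\kappa(\cdot,y)$ is positive. We have $Lh=\delta_y-\kappa h$ and $\sum_x\kappa(x)h(x)=1$, so in particular $h(y)\le1$. The inequality $4(\sqrt a-\sqrt b)^2\le(a-b)(\ln a-\ln b)$ gives
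$$4\,\mathcal E(\sqrt h)\le\langle\ln h,Lh\rangle=\ln h(y)+\sum_x\kappa(x)h(x)\ln\frac1{h(x)}\le\ln\kappa(V),$$
where the last step uses Jensen's inequality. ∎

*Proof of Lemma 4.* Work in one component. Let $\omega$ be a positive probability distribution on it, and put $\Phi_\omega(x)=\mathrm{KL}(p_x\|\omega)$. For $y\sim x$,
$$\Phi_\omega(y)=\mathrm{KL}(p_y\|p_x)+\langle p_y,\ln(p_x/\omega)\rangle .$$
Sum over the neighbors of $x$, using $\sum_{y\sim x}p_y=(1+d_x)p_x-\delta_x$. This yields
$$\big((I+L)\Phi_\omega\big)(x)=\ln\frac{p_x(x)}{\omega(x)}-\sigma(x). \tag{4}$$
For (i), take $\omega$ uniform and sum (4) over $x$. The left side sums to $\sum_x\Phi_\omega(x)\ge0$, and each logarithm is at most $\ln n$. Then add over the components. For (ii), take $\omega=p_u$. The logarithm is nonnegative, since $g(u,x)\le g(x,x)$. ∎

## B Analysis of the HOSS oracle

Lemmas 11–13 concern one copy of a level, with no computation abandoned. The first shows that a shared landmark is evidence of small resistance, for every edge of the graph.

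**Lemma 11.** *At every level and for every edge $uv$,*
$$\Pr[S(u)\cap S(v)\ne\emptyset]\le24\,r_{uv}/R(u,v).$$

*Proof of Lemma 11.* At a near level, Lemma 1 gives
$$\Pr[w\in S(u)]\le\frac1s\cdot\frac st\cdot3d_w\,g_{\mathbf 1+d/t}(u,w)=3\rho_u^t(w).$$
At a far level, let $\pi(x,y)$ be the probability that one plain walk from $x$ marks $y$. By Lemma 1,
$$\tfrac12\min\{d_y,t\}\,g(x,y)\le\pi(x,y)\le3t\,g(x,y). \tag{5}$$
Hence
$$\Pr[w\in S(u)]\le\frac1s\cdot\frac sQ\cdot\frac Qt\sum_y\rho_u^t(y)\,\pi(w,y)\le3\sum_y\rho_u^t(y)\,g(y,w)\le3p_u(w). \tag{6}$$
The last step holds because $g_{\mathbf 1+d/t}\operatorname{diag}(d/t)\,g=g-g_{\mathbf 1+d/t}$, by (2).

In both cases, for every set $A$, the expectation of $|S(u)\cap A|$ is at most three times the probability that the plain walk from $u$ visits $A$. Take $A$ from Lemma 2. A common landmark lies in $S(u)\cap A$ or in $S(v)\setminus A$. The probability in question is therefore at most $12(g(u,u)+g(v,v))/R(u,v)$, and Lemma 1 finishes the proof. ∎

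Now fix a smooth edge $uv$, with its $t$ and $\nu$. Let $\Lambda=O(\log n)$ bound the number of levels with this value of $t$. Near levels handle the case where $\nu$ is concentrated, and far levels the case where it is spread out.

**Lemma 12.** *If the vertices with $\nu(y)>1/Q$ have $\nu$-mass at least $\beta$, then at some near level $\Pr[S(u)\cap S(v)\neq\emptyset]=\Omega(\beta/\Lambda)$.*

*Proof of Lemma 12.* By Lemma 1, $\nu(y)\le\rho_u^t(y)\le2/t$. So each of these vertices satisfies $1/s<\nu(y)\le2/s$ for a power of two $s\in[t,Q]$. For some $s$, the corresponding class has mass at least $\beta/\Lambda$, and hence at least $\beta s/(2\Lambda)$ members. It contains a landmark $y$ of the near level $(t,s)$ with probability $\Omega(\beta/\Lambda)$.

By Lemma 1 and (S1), a $t$-walk from $u$ visits $y$ with probability at least $t\rho_u^t(y)/2\ge t/(2s)$. Thus $y\in S(u)$ with probability at least $1-e^{-1/2}$. The same holds independently for $v$. ∎

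**Lemma 13.** *If the vertices with $\nu(y)\le1/Q$ have $\nu$-mass at least $\beta$, then at some far level $\Pr[S(u)\cap S(v)\ne\emptyset]=\Omega(\beta^5/\Lambda)$.*

*Proof of Lemma 13.* Restrict $\nu$ and scale it down, so that $\nu\le1/Q$ everywhere and $\nu(V)=\beta$. Then
$$\sum_y\nu(y)\,g(x,y)\le1/Q\qquad\text{for every }x. \tag{7}$$

*The appropriate level.* For each vertex $w$, let
$$Y_w=\{y\in\operatorname{supp}\nu:\ p_u(w)/2\le p_y(w)\le2p_u(w)\}.$$
Fix $y$ in the support. By (S2), the vertices $w$ that violate the left inequality have $p_u$-mass at most $1/2$, and those that violate the right one have $p_u$-mass at most $1/4$. Therefore $\sum_wp_u(w)\,\nu(Y_w)\ge\beta/4$. Since $\nu(Y_w)\le\beta$, the vertices with $\nu(Y_w)\ge\beta/8$ have $p_u$-mass at least $1/8$. Call such a vertex *useful* if also $p_u(w)\ge1/(16n)$. The useful vertices have $p_u$-mass at least $1/16$.

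Assign to each useful $w$ the power of two $s$ with
$$16/\beta\le s\,p_u(w)<32/\beta. \tag{8}$$
Applying (7) at $x=w$ gives $\beta p_u(w)/16\le1/Q$, so $s\ge Q$. Also $s<512n/\beta\le2^{14}Jn$. Thus $(t,s)$ is a far level. Some value of $s$ is assigned to useful vertices of total $p_u$-mass at least $1/(16\Lambda)$. By (8) there are at least $\beta s/(512\Lambda)$ of them, so one of them is a landmark of this level with probability $\Omega(\beta/\Lambda)$. Condition on the set of landmarks, and fix such a landmark $w$.

*The coverage of $w$.* For $y\in Y_w$, we have $g(w,y)=p_y(w)$ and $\min\{d_y,t\}\ge\beta t$. So (5) and (8) give
$$4t/s\le\pi(w,y)\le192\,t/(\beta s).$$
Put $X=(Q/t)\,\nu(C[w]\cap Y_w)$. Since $t\le Q$, each $y\in Y_w$ is covered with probability at least $1-e^{-4t/Q}\ge t/(2Q)$. Hence $\mathbb EX\ge\beta/16$.

Let $X_i$ be $Q/t$ times the $\nu$-mass of the vertices of $Y_w$ marked by the $i$-th walk of $w$. The $X_i$ are independent, $X\le\sum_iX_i$, and $\sum_i\mathbb EX_i\le192$. By the Markov property at the first visit to $\{y,y'\}$, one walk marks two given distinct vertices $y,y'$ with probability at most $\pi(w,y)\pi(y,y')+\pi(w,y')\pi(y',y)$. Using (5) and (7),
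$$\mathbb EX_i^2\le\frac{Q^2}{t^2}\sum_{y\in Y_w}\nu(y)\,\pi(w,y)\Big(\nu(y)+2\sum_{y'}\nu(y')\,\pi(y,y')\Big)\le\frac Qt\cdot\frac{1+6t}{Q}\,\mathbb EX_i\le7\,\mathbb EX_i .$$
Thus $\mathbb EX^2\le192^2+7\cdot192$. By the Paley–Zygmund inequality, $X\ge\beta/32$ with probability $\Omega(\beta^2)$.

*Both endpoints find $w$.* Condition on a coverage with $X\ge\beta/32$. By (S1), each of the $Q/t$ walks from $u$ halts in $C[w]$ with probability at least $tX/Q$. So $w\in S(u)$ with probability at least $1-e^{-X}=\Omega(\beta)$, and the same holds independently for $v$. The product of the probabilities in the three steps is $\Omega(\beta^5/\Lambda)$. ∎

*Proof of Theorem 7.* We begin with the running times. In one copy of a far level, the expected number of preprocessing walks is at most $n/Q$. Their expected total number of moves is
$$\frac1Q\sum_w\sum_yg(w,y)\,d_y=\frac{2|E|}Q .$$
The landmarks are listed without scanning $V$, by drawing the geometric gaps between consecutive identifiers. So preprocessing one copy takes $O(m/Q)$ expected operations, each of polylogarithmic cost.

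Computing a label takes $O(Q)$ expected moves. Summing the union bound (6) over $w$ shows that it also retrieves at most $3$ landmark entries from the dictionary in expectation. There are $O(M\log^2n)$ copies in total, so the limits imposed in Section 5 give the stated worst-case bounds.

By (S1), every smooth edge satisfies the hypothesis of Lemma 12 or of Lemma 13. For small $c_0$, it therefore has a level at which its labels intersect with probability at least $2\gamma$. By Markov's inequality, with large enough constants in the limits, the preprocessing or one of the two label computations is abandoned with probability at most $\gamma$. The intersection probability thus remains at least $\gamma$. Abandoning computations only shrinks labels, so Lemma 11 remains valid.

Chernoff bounds over the $M$ copies, and a union bound over edges and levels, show that w.h.p. both of the following hold:

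- every smooth edge is certified;
- every certified edge has a level with intersection probability at least $\gamma/4$.

By Lemma 11, the second statement gives $R(e)\le96\,r_e/\gamma$ for certified edges. So all the $\tilde R_e$ are overestimates. The first statement and Theorem 5 give
$$\sum_e\tilde R_e\le96\,n/\gamma+O(n\log^4n)=O(n\log^6n).$$
The sampling coins are independent of these estimates. Fact A and a Chernoff bound complete the proof. ∎

## C Analysis of the lower bound

*Proof of Theorem 10.* We choose a large constant $K$, and then $c$ sufficiently small. Let $b=100D$. Let $\ell$ be the largest even integer at most $m/(Kn)$, and $N$ the largest even integer at most $n/\ell$. Then $\ell\ge2b$, $N\ge K-2$ and $N\ell\ge n/2$. Fix a $b$-regular bipartite graph $\Gamma$ on $[\ell]$.

*The instances.* Take $N$ *blocks*, split into two *sides* of $N/2$ blocks each. Block $B$ has vertices $(B,i)$ for $i\in[\ell]$. For $i<j$ and every block $B$, we add one edge:

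- if $ij\notin\Gamma$, the edge from $(B,i)$ to $(B,j)$;
- if $f=ij\in\Gamma$, the *external* edge from $(B,i)$ to $(\tau_f(B),j)$.

Here the $\tau_f$ are independent uniform side-preserving permutations of the blocks.

Choose uniformly an edge $f^*\in\Gamma$, a block $A$, and a block $A'$ on the other side. In *world 0* the graph is left unchanged. In *world 1* the values $\tau_{f^*}(A)$ and $\tau_{f^*}(A')$ are exchanged. The $f^*$-edges leaving $A$ and $A'$, and the blocks at their ends, are *special*. The query is the special edge leaving $A$. Finally, name the blocks by a uniform bijection with $[N]$, order every adjacency list uniformly, and pad with isolated vertices. Both graphs are simple and have at most $m$ edges.

In world 0, the query is uniform among the $N\ell b/2\ge25Dn$ external edges, so it is kept with probability at most $0.1+0.04$. In world 1, the two special edges are the only edges between the sides, and given the graph each is equally likely to be the query. The query is therefore kept with probability at least $0.45$. Assuming that both conclusions of the theorem fail, we show that the two worlds cannot be distinguished this well.

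*Few external edges are read.* At the end of preprocessing, reveal for free every list of which at least a quarter has been read. While at most half of a list has been read, a new entry is external with conditional probability at most $2b/(\ell-1)$. A phase reads further entries of a list, or receives them for free, only after spending at least $(\ell-1)/4$ probes on it. Each list has just $b$ external entries. So each phase reads, in expectation, at most $6b/(\ell-1)$ new external entries per allowed probe.

By Markov's inequality, except with total probability $0.04$, the two phases read in both worlds at most
$$P'=\frac{600\,bP}{\ell-1}\qquad\text{and}\qquad Q'=\frac{600\,bQ}{\ell-1}$$
new external entries. We stop an execution that would exceed these numbers. For small $c$, our assumption gives $P'\le N/K$ and $Q'(P'+Q')\le N/K$.

*Coupling the worlds.* Let the worlds share the tape, the permutations before the exchange, $f^*$, $A$ and $A'$. For each name and each $i$, they also share the order of the second coordinates in the corresponding list. Bind names to blocks lazily, when an external edge is read or the query is posed. An unbound name then receives a uniform nameless block, and a nameless block receives a uniform unused name.

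During preprocessing, make the same choices in both worlds. The executions agree unless a special block is named. In world 0, preprocessing is independent of $(f^*,A,A')$, and each special block is uniform given the permutations. So this event has probability at most $8P'/N$. The four special blocks are distinct except with probability $4/N$. Outside these events, give the two blocks of the query the same unused names in both worlds.

During the query, call the reading of a previously unknown external edge *bad* if it binds a name to a special block, or leads to a block that is named or special. Consider either world, and condition on the special edges and on all bindings and edges revealed so far, with no bad reading yet. At most $k=2(P'+Q')+5\le N/4$ blocks are named or special. A newly bound block is uniform among at least $N-k$ blocks. Unless that binding is bad, the edge being read is not special, and its far end is uniform among at least $N/2-k$ blocks. Each reading is thus bad with probability $O(k/N)$, and some reading is bad with probability $O(Q'k/N)=O(1/K)$.

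While neither world has a bad reading, each new external edge returns a uniform unused name, which we choose identically in both. The answers therefore differ with probability at most $0.04+O(1/K)$. For large $K$ this is less than $0.45-0.14$, a contradiction. ∎
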